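\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\bsep}{\beta_{\mathrm{sep}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Polyspectra on finite groups and Noether's bound for separating invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many polyspectra are needed, in the worst case, to recover a signal from the isotropic field obtained by translating it at random under a finite group $G$. This number is the separating Noether number of $G$, for which the classical bound is $|G|$. We prove that, up to a factor $|G|^{o(1)}$, it equals the largest order $M(G)$ of an element of $G$. For simple groups it is at most $M(G)^{3+o(1)}$, and for the symmetric group of degree $n$ it is $\exp(\Theta(\sqrt{n\log n}))$. The proof combines the trace of the matrix that averages tensor powers of a representation with the geometry of log canonical centres. We also give applications to interpolation on orbits and to symmetric powers.

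\medskip
\textbf{AMS Classification.} 13A50; 14F18; 20C15; 62M15
\end{abstract}

\section{Introduction}

The moments of an isotropic random field are governed by the representation theory of its symmetry group. Marinucci and Peccati \cite{MP} made this precise on the sphere. They showed that a polyspectrum is a fixed vector of the matrix obtained by averaging a tensor product of representations over the group, and they read off the admissible polyspectra from the structure of this matrix. Here we use this description of polyspectra to pose a converse question. A signal is translated by a uniformly distributed element of a finite group $G$, and we are given the polyspectra of the resulting field up to some degree. How large must this degree be if \emph{every} signal is to be determined up to translation?

The answer, written $\bsep(G)$, controls the worst-case sample complexity of orbit recovery at high noise \cite{BBKNPW}. In invariant theory it is called the \textsl{separating Noether number} \cite{DK,KK}. It is at most the Noether number $\beta(G)$, the degree needed to generate the ring of invariants of any representation, and Noether \cite{Noether} proved that $\beta(G)\leq|G|$. Schmid \cite{Schmid} showed that equality holds only for cyclic groups, and gave bounds in terms of subgroups and quotients. Cziszter and Domokos \cite{CD} classified the groups with $\beta(G)\geq|G|/2$. Heged\H{u}s, Mar\'oti and Pyber \cite{HMP} proved that $|G|/\beta(G)$ is bounded only when $G$ has a cyclic subgroup of bounded index, and that $\beta(G)\leq|G|^{39/40}$ for simple groups of Lie type. Precise results on $\bsep$ are known for abelian groups \cite{Domokos}; see also \cite{CO} for rational-valued signals on such groups. For simple groups, however, we know of no earlier general bound on $\bsep$ that improves on those for $\beta$.

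In the other direction, $\bsep(G)$ is at least the largest order $M(G)$ of an element of $G$. The gap between the two bounds can be very large. For the symmetric group $\mathfrak{S}_n$ the upper bounds above have the form $n!^{1-o(1)}$, whereas $\log M(\mathfrak{S}_n)\sim\sqrt{n\log n}$. In \cite{HMP} it is asked whether $\beta(G)\leq M(G)^2$ for every finite simple group.

We show that, for separating invariants, the lower bound gives the right order of magnitude. For all finite groups,
\begin{equation}
M(G)\;\leq\;\bsep(G)\;\leq\;M(G)\,|G|^{O(1/\log\log|G|)}. \label{intro}
\end{equation}
For simple groups we obtain $\bsep(G)\leq M(G)^{3+o(1)}$. We also obtain $\bsep(G)\leq M(G)^2$ for all sufficiently large simple groups, except possibly the classical groups over fields with at most four elements. We do not bound $\beta(G)$ itself, so the question of \cite{HMP} remains open as posed, for generators.

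Our geometric tools come from the study of adjoint linear systems. Cutting down log canonical centres is the method of Angehrn and Siu \cite{AS} and Kawamata \cite{Kawamata}, and we account for its cost as Helmke does \cite{Helmke}. Producing a section because a Hilbert polynomial cannot have too many zeros is the device of Koll\'ar \cite{Kollar}. Vanishing theorems were applied to finite sets in projective space in \cite{EV}, and invariant centres were used for finite group actions in \cite{PS}. Two further observations lead to (\ref{intro}). First, an invariant centre of dimension at most $\sqrt{\log|G|}$ can be reached at a cost of only $\exp(O(\sqrt{\log|G|}))$. Second, the number of independent polyspectra on such a centre is the trace of an averaging matrix. It therefore satisfies a linear recurrence whose length depends on the orders of the elements of $G$, and not on $|G|$.

The paper is organized as follows. Section \ref{setting} fixes the setting, and Section \ref{prelim} collects the background from algebraic geometry. Section \ref{centres} studies polyspectra on a log canonical centre, and Section \ref{main} contains the main theorem. Section \ref{examples} deduces (\ref{intro}) and treats the simple groups. Section \ref{further} discusses applications and remaining questions.

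Throughout, $G$ is a finite group with $|G|\geq2$, representations are complex and finite-dimensional, and logarithms are natural.

\section{General setting}\label{setting}

Let $D$ be a representation of $G$ on a vector space $V$. We write $gv$ for $D(g)v$. If $v\in V$ and $g$ is uniform on $G$, then the random vector $gv$ is isotropic, that is, its law is $G$-invariant. When $V$ is a space of functions on a finite $G$-set, $gv$ is an isotropic random field.

\bigskip

\noindent\textbf{Definition A.} (\textbf{A1}) The \textsl{polyspectrum of degree $n$} of $v$ is
\[
S_n(v)=E\left[(gv)^{\otimes n}\right]=\Delta_n\,v^{\otimes n},
\qquad \Delta_n=\frac1{|G|}\sum_{g\in G}D(g)^{\otimes n}.
\]
(\textbf{A2}) We denote by $\bsep(G)$ the least integer $K$ with the following property: in every representation, two vectors with the same polyspectra of degrees $1,\dots,K$ lie in the same orbit.

\bigskip

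The matrix $\Delta_n$ is the projection onto the invariant tensors. Hence the linear functionals of $S_n(v)$ are exactly the homogeneous invariant polynomials of degree $n$, evaluated at $v$. So $\bsep(G)$ is the least $K$ such that invariants of degree at most $K$ separate orbits in every representation.

\bigskip

\noindent\textbf{Definition B.} We write $M(G)$ for the largest order of an element of $G$, and $\nu(G)$ for the number of distinct element orders. Let $\mathcal{R}$ be the set of roots of unity whose order is the order of some element of $G$, and put $\rho(G)=|\mathcal{R}|$.

\bigskip

In any representation, all eigenvalues of elements of $G$ belong to $\mathcal{R}$. Clearly
\begin{equation}
M(G)\leq\rho(G)\leq\nu(G)M(G). \label{rho}
\end{equation}
The following lower bound is well known.

\begin{proposition}\label{lower}
One has $\bsep(G)\geq M(G)$.
\end{proposition}

\begin{proof}
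Let $h$ have order $M(G)$, and let $\chi$ be a faithful character of $\langle h\rangle$. Extend $\chi$ by zero to a function $f$ on $G$, viewed as a vector of the regular representation. Then $hf=\chi(h)^{-1}f$, so that $S_n(f)=S_n(hf)=\chi(h)^{-n}S_n(f)$. Thus $S_n(f)=0=S_n(0)$ for $1\leq n<M(G)$, although $f\neq0$.
\end{proof}

Let $N=\dim V\geq1$. We regard $V$ as the affine chart $\{x_0\neq0\}$ of the projective space $\PP$ of lines in $\mathbb{C}\oplus V$, where $G$ acts trivially on the first summand. The $G$-module $H^0(\PP,\OO(k))$ is then the space of polynomials on $V$ of degree at most $k$.

\section{Preliminary material}\label{prelim}

\subsection{Log canonical centres}

We refer to \cite[Chapter 9]{Laz} and \cite{Kawamata} for the notions in this section. Let $B$ be an effective $\mathbb{Q}$-divisor on $\PP$. Let $\pi:Y\to\PP$ be a birational morphism from a smooth projective variety, and let $E$ be a prime divisor on $Y$. The \textsl{centre} of $E$ is $c(E)=\pi(E)$, and its \textsl{log discrepancy} is
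\[
a(E,B)=1+\ord_E K_{Y/\PP}-\ord_E B.
\]
We say that $B$ is \textsl{log canonical} (lc) at $x$ if $a(E,B)\geq0$ whenever $x\in c(E)$. The points where this fails form a closed set, the \textsl{non-lc locus}. An \textsl{lc centre} of $B$ is a subvariety $c(E)$ with $a(E,B)=0$ that is not contained in the non-lc locus. There are finitely many lc centres.

If $B$ is lc at $x$ and $\mathfrak{a}$ is a nonzero ideal sheaf vanishing at $x$, the \textsl{threshold} is
\[
\lct_x(B;\mathfrak{a})=\min\left\{\frac{a(E,B)}{\ord_E\mathfrak{a}}:\ x\in c(E),\ \ord_E\mathfrak{a}>0\right\}.
\]
It is rational and is attained on any log resolution of $B$ and $\mathfrak{a}$. We use the same notation for an effective $\mathbb{Q}$-divisor in place of $\mathfrak{a}$. We shall need the following result \cite[Proposition 1.5]{Kawamata}.

\begin{description}
\item[Intersections --] If $B$ is lc at $x$ and $Z_1,Z_2$ are lc centres through $x$, then every irreducible component of $Z_1\cap Z_2$ through $x$ is an lc centre.
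\end{description}

Consequently, if there is an lc centre through $x$, then there is one that is contained in all the others through $x$. We denote it by $Z_x(B)$. If there is none, we set $Z_x(B)=\PP$. We also put
\[
b_x(B)=\lct_x(B;\mathfrak{m}_x),
\]
where $\mathfrak{m}_x$ is the ideal of the point $x$. The next inequality goes back to \cite{Helmke}; we include a proof.

\begin{lemma}\label{deficit}
If $B$ is lc at $x$, then $b_x(B)\leq\dim Z_x(B)$.
\end{lemma}

\begin{proof}
Write $Z=Z_x(B)$, $d=\dim Z$ and $b=b_x(B)$. If $Z=\PP$, use the exceptional divisor of the blow-up of $x$. If $d=0$, then $b=0$ by definition.

Suppose that $0<d<N$ and $b>d$. Let $H_1,\dots,H_d$ be general hyperplanes through $x$, and let $B'=B+H_1+\dots+H_d$. On a log resolution of $B$ and $\mathfrak{m}_x$, the pull-back of $H_j$ is the divisor of $\mathfrak{m}_x$ plus a general member of a base point free system. By Bertini's theorem, $B'$ is lc at $x$ and $b_x(B')\geq b-d>0$. Hence $\{x\}$ is not an lc centre of $B'$.

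On the other hand, $Z$ and the $H_j$ are lc centres of $B'$, and $Z\cap H_1\cap\dots\cap H_d$ is finite. Applying the intersection property $d$ times shows that $\{x\}$ is an lc centre of $B'$, a contradiction.
\end{proof}

\subsection{Multiplier ideals}

Let $\mathfrak{a}_1,\mathfrak{a}_2$ be nonzero ideal sheaves and let $s_1,s_2\geq0$ be rational. Fix a log resolution of $B,\mathfrak{a}_1,\mathfrak{a}_2$. Let $\mathcal{E}$ be the finite set of prime divisors on it that are exceptional or occur in these data. The \textsl{multiplier ideal} $\JJ(B;\mathfrak{a}_1^{s_1}\mathfrak{a}_2^{s_2})$ consists, at each point, of the germs $f$ such that
\[
\ord_E f>-a(E,B)+s_1\ord_E\mathfrak{a}_1+s_2\ord_E\mathfrak{a}_2
\]
for every $E\in\mathcal{E}$ whose centre contains that point. It does not depend on the resolution. In particular, it is $G$-stable when the data are. We use Nadel's theorem in the following form \cite[Section 9.4]{Laz}.

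\begin{description}
\item[Vanishing --] Suppose that $\mathfrak{a}_1(e_1)$ and $\mathfrak{a}_2(e_2)$ are globally generated. If $k+N+1>\deg B+s_1e_1+s_2e_2$, then
\[
H^i\bigl(\PP,\JJ(B;\mathfrak{a}_1^{s_1}\mathfrak{a}_2^{s_2})(k)\bigr)=0\quad\text{for all }i>0.
\]
\end{description}

Thus the relevant measure of the cost of $B$ is $\deg B-N$, rather than $\deg B$.

\section{Polyspectra on a log canonical centre}\label{centres}

\subsection{A lifting statement}

Our first lemma is an equivariant form of the usual tie-breaking argument. It allows us to extend functions from a centre to polynomials of controlled degree.

\begin{lemma}\label{lift}
Let $B$ be a $G$-invariant effective $\mathbb{Q}$-divisor that is lc at $x\in V$, and suppose that $Z=Z_x(B)\neq\PP$. Let $W=\bigcup_g gZ$, with its reduced structure and ideal sheaf $\mathfrak{w}$. Then there is a $G$-stable ideal sheaf $\JJ$ with the following properties.
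\begin{enumerate}
\item $\JJ=\OO$ near every point of $Gx$.
\item Both $\JJ(k)$ and $(\JJ\cap\mathfrak{w})(k)$ have no higher cohomology for $k\geq\deg B-N$.
\item Let $y\notin Gx$. If $B$ is not lc at $y$, or if $\{y\}$ is an lc centre, then $\JJ\subseteq\mathfrak{m}_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the union of the non-lc locus and of all the lc centres that do not meet $Gx$. It is closed, $G$-stable and disjoint from $Gx$. Let $\mathfrak{c}$ be its ideal sheaf. Choose a log resolution of $B,\mathfrak{w},\mathfrak{c}$ such that every lc centre is the centre of some $E\in\mathcal{E}$ with $a(E,B)=0$.

For rational $\varepsilon,\delta\in(0,1)$ and $s\geq0$, put
\[
\alpha_s(E)=a(E,B)+\varepsilon\ord_EB-s\ord_E\mathfrak{w}-\delta\ord_E\mathfrak{c}.
\]
The $G$-stable ideal $\JJ_s=\JJ((1-\varepsilon)B;\mathfrak{w}^s\mathfrak{c}^\delta)$ is defined by the conditions $\ord_Ef>-\alpha_s(E)$, for $E\in\mathcal{E}$. Let
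\[
\gamma=\lct_x((1-\varepsilon)B;\mathfrak{w}).
\]
By invariance, the threshold is the same at every point of $Gx$. It is positive, because $a(E,B)=0$ implies $\ord_EB>0$. It is $O(\varepsilon)$, because some divisor with $a(E,B)=0$ has centre $Z$.

Choose $e_1,e_2$ such that $\mathfrak{w}(e_1)$ and $\mathfrak{c}(e_2)$ are globally generated. We take $\delta$ small, and then $\varepsilon$ much smaller than $\delta$. In this way we ensure that $\gamma e_1+\delta e_2<1$ and that, for all $E\in\mathcal{E}$ and $s\in[0,\gamma]$,
\begin{align}
a(E,B)>0\ &\Longrightarrow\ \alpha_s(E)>0, \label{typeone}\\
c(E)\subseteq C\ &\Longrightarrow\ \lceil a(E,B)\rceil-1<\alpha_s(E)<a(E,B). \label{typetwo}
\end{align}
For (\ref{typetwo}) we use that $\ord_E\mathfrak{c}\geq1$ when $c(E)\subseteq C$. We set $\JJ=\JJ_0$ and compare it with $\JJ_\gamma$. There are three kinds of divisors in $\mathcal{E}$.

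(a) If $a(E,B)>0$, then $E$ imposes no condition on either ideal, by (\ref{typeone}).

(b) Suppose that $a(E,B)\leq0$ and $c(E)\subseteq C$. By (\ref{typetwo}), $E$ imposes on both ideals the same condition $\ord_Ef\geq1-\lceil a(E,B)\rceil$. This condition forces $f$ to vanish on $c(E)$.

(c) In the remaining case, $a(E,B)=0$ and $c(E)$ is an lc centre through some point $gx$. Then $\ord_E\mathfrak{c}=0$, so that $\alpha_0(E)>0$ and $\alpha_\gamma(E)\geq0$. Thus $E$ imposes no condition on $\JJ_0$, and it imposes one on $\JJ_\gamma$ only if $\alpha_\gamma(E)=0$. When this happens, $c(E)$ lies in $W$ and contains $Z_{gx}(B)=gZ$. All components of $W$ have the same dimension, so $c(E)=gZ$, and the condition is that $f$ vanishes on $gZ$.

For every $g$, the threshold $\gamma$ at $gx$ is attained by some $E\in\mathcal{E}$. This divisor satisfies $\alpha_\gamma(E)=0$ and $gx\in c(E)$, so it is of kind (c), with centre $gZ$. We conclude that $\JJ_\gamma=\JJ\cap\mathfrak{w}$.

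Property 2 now follows from the vanishing theorem, since
\[
(1-\varepsilon)\deg B+\gamma e_1+\delta e_2<\deg B+1.
\]
Property 1 holds because only divisors of kind (b) impose conditions on $\JJ$. Finally, a point $y$ as in property 3 lies on the centre of a divisor of kind (b).
\end{proof}

\subsection{The trace of the averaging matrix}

We now count the invariants on a centre. This is where the orders of the elements of $G$ enter.

\begin{proposition}\label{nonvanishing}
Let $B$ be a $G$-invariant effective $\mathbb{Q}$-divisor that is lc at $x\in V$, with $\deg B\leq N+t$ for some $t\geq0$. Suppose that $Z=Z_x(B)$ has dimension $d\geq1$. Then there is an invariant polynomial of degree at most $t+2(d+1)\rho(G)$ that vanishes at $x$ but not identically on $Z$.
\end{proposition}

\begin{proof}
Take $W,\mathfrak{w},\JJ$ as in Lemma \ref{lift}. If $Z=\PP$, take $W=\PP$, $\mathfrak{w}=0$ and $\JJ=\OO$. Then $\QQ=\JJ/(\JJ\cap\mathfrak{w})$ is a $G$-stable ideal sheaf of $\OO_W$. Put $k_0=\lceil t\rceil$. For $k\geq k_0$, the sheaf $\QQ(k)$ has no higher cohomology, and the map $H^0(\JJ(k))\to H^0(\QQ(k))$ is onto. By averaging over $G$, this map is also onto on invariants. We study
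\[
P(k)=\dim H^0(\QQ(k))^G,\qquad k\geq k_0.
\]

\textit{Step 1: $P$ is nondecreasing and unbounded.} The scheme $W$ is reduced and each of its components meets $V$. Hence multiplication by the invariant coordinate $x_0$ is injective on sections of $\QQ$, and $P$ is nondecreasing.

For large $k$ the sheaf $\JJ(k)$ is globally generated, so it has a section that vanishes nowhere on $Gx$. The product $h$ of the translates of this section is an invariant section of a twist of $\JJ$, and $h(x)\neq0$. The set $Z\cap V$ is infinite and invariants separate orbits, so some invariant $u$ is nonconstant on it. The functions $h,hu,hu^2,\dots$ are linearly independent on $Z$. Thus $P$ is unbounded.

\textit{Step 2: $P$ satisfies a short recurrence.} For $g\in G$ and $k\in\mathbb{Z}$, let
\[
\chi_g(k)=\sum_i(-1)^i\tr\bigl(g\mid H^i(\QQ(k))\bigr).
\]
The dimension of the space of invariants is the trace of the averaging matrix. Therefore
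\begin{equation}
P(k)=\frac1{|G|}\sum_{g\in G}\chi_g(k),\qquad k\geq k_0. \label{trace}
\end{equation}
Let $U=H^0(\PP,\OO(1))$. The Koszul complex with terms $\Lambda^jU\otimes\OO(-j)$ is an exact equivariant complex of vector bundles. It remains exact after tensoring with $\QQ(k)$, and so
\[
\sum_{j=0}^{N+1}(-1)^j\tr(g\mid\Lambda^jU)\,\chi_g(k-j)=0\qquad\text{for all }k\in\mathbb{Z}.
\]
The characteristic roots of this recurrence are the eigenvalues of $g$ on $U$, which lie in $\mathcal{R}$. By (\ref{trace}), there are polynomials $p_\zeta$ such that
\[
P(k)=\sum_{\zeta\in\mathcal{R}}p_\zeta(k)\,\zeta^k,\qquad k\geq k_0.
\]
Since $\dim W=d$, we have $P(k)=O(k^d)$. It follows that every $p_\zeta$ has degree at most $d$. Indeed, if the largest degree were $e>d$, then the coefficient of $k^e$ would be a nonzero periodic function of $k$ tending to zero.

Hence $P$ satisfies the linear recurrence with characteristic polynomial $\prod_{\zeta\in\mathcal{R}}(X-\zeta)^{d+1}$, which has order $w=(d+1)\rho(G)$. Constant sequences satisfy it too, because $1\in\mathcal{R}$.

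\textit{Step 3: conclusion.} If $P$ were constant on $w$ consecutive integers $k\geq k_0$, it would be constant from there on, contrary to Step 1. Since $P$ is nondecreasing and integer-valued, we get
\[
P(k_0+w-1)\geq1,\qquad P(k_0+2w-2)\geq2.
\]
So some nonzero invariant section of $\QQ(k_0+2w-2)$ vanishes at $x$. It lifts to an invariant polynomial of degree at most $t+2w$. This polynomial is invariant and nonzero on $W$, so it is nonzero on $Z$.
\end{proof}

\section{Separation of orbits}\label{main}

\subsection{Centres of large dimension}

When a centre has large dimension, a dimension count gives a cheaper way to cut it than Proposition \ref{nonvanishing}.

\begin{lemma}\label{projection}
Let $X\subset V$ be a finite $G$-stable set with at most $e^\ell$ points. Let $Z_1,\dots,Z_r$ be irreducible subvarieties of $\PP$ of dimension $d\geq1$, and let $\eta>0$. Then there is a $G$-invariant effective $\mathbb{Q}$-divisor $F$, of degree at most $e^{\ell/d}+\eta$, that has multiplicity at least $1$ at every point of $X$ and whose support contains no $Z_j$.
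\end{lemma}

\begin{proof}
Choose a linear projection $\PP\dashrightarrow\PP^d$ whose centre misses $X$ and all the $gZ_j$. It maps each $gZ_j$ onto $\PP^d$. Given an integer $\mu\geq1$, put $k=\lceil e^{\ell/d}(\mu+d)\rceil$. Then
\[
\binom{k+d}{d}>\frac{k^d}{d!}\geq e^\ell\,\frac{(\mu+d)^d}{d!}>e^\ell\binom{\mu-1+d}{d}.
\]
So some nonzero form of degree $k$ on $\PP^d$ vanishes to order at least $\mu$ on the image of $X$. Its pull-back defines a divisor $F_0$ of degree $k$ on $\PP$. This divisor has multiplicity at least $\mu$ at each point of $X$, and it contains no $gZ_j$. For $\mu$ large, $F=(\mu|G|)^{-1}\sum_g gF_0$ has the required properties.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm}
Let $\ell=\log(2|G|)$, let $m\geq0$ be an integer, and set
\begin{equation}
K=2^m\left(\ell\,e^{\ell/(m+1)}+2\ell^2+2(m+1)\rho(G)\right). \label{K}
\end{equation}
Then the following hold in every representation $V$ of $G$.
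\begin{enumerate}
\item Two vectors with the same polyspectra of all degrees up to $K$ lie in the same orbit. That is, $\bsep(G)\leq K$.
\item Every function on an orbit is the restriction of a polynomial of degree at most $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x,y\in V$ be such that all invariants of degree at most $K$ agree at $x$ and $y$. We allow $x=y$. Put $X=Gx\cup Gy$. Polynomials on a subrepresentation extend to $V$ by an equivariant projection, and this preserves degrees and invariance. We may therefore assume that $X$ spans $V$ and that $V\neq0$. Thus $1\leq N\leq2|G|=e^\ell$. Note also that $\ell>1$.

\textit{Step 1: the construction.} We build $G$-invariant effective $\mathbb{Q}$-divisors $B_i$ and nonempty sets $A_i\subseteq\{x,y\}$, such that $A_i$ is exactly the set of points of $\{x,y\}$ at which $B_i$ is lc. We start with $B_0=0$ and $A_0=\{x,y\}$, and we write
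\[
d_i=\max_{p\in A_i}\dim Z_p(B_i).
\]
If $d_i=0$, we stop. Otherwise we choose a $G$-invariant effective $\mathbb{Q}$-divisor $F_i$ such that
\begin{itemize}
\item $F_i$ has multiplicity at least $1$ at $x$ and at $y$;
\item the support of $F_i$ contains none of the varieties $Z_p(B_i)$, $p\in A_i$, that have dimension $d_i$.
\end{itemize}
The choice is made in Steps 2 and 3. We then put
\[
c_i=\max_{p\in A_i}\lct_p(B_i;F_i),\qquad B_{i+1}=B_i+c_iF_i,
\]
and we let $A_{i+1}$ be the set of $p\in A_i$ attaining this maximum. The divisor $B_{i+1}$ is lc at the points of $A_{i+1}$, and at no other point of $\{x,y\}$.

Every lc centre of $B_i$ through $p\in A_i$ contains $Z_p(B_i)$. Hence $\lct_p(B_i;F_i)>0$ if and only if $Z_p(B_i)$ is not contained in the support of $F_i$. In particular $c_i>0$.

Now let $p\in A_{i+1}$. Its threshold is positive, so $Z_p(B_i)$ is not contained in the support of $F_i$. Therefore $Z_p(B_i)$ either equals $\PP$ or remains an lc centre of $B_{i+1}$. A divisor attaining the threshold gives an lc centre of $B_{i+1}$ through $p$ that lies in the support of $F_i$. It follows that $Z_p(B_{i+1})$ is strictly contained in $Z_p(B_i)$. Thus $d_{i+1}<d_i$.

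Moreover, for $p\in A_{i+1}$ and any $E$ with centre $\{p\}$, we have $\ord_EF_i\geq\ord_E\mathfrak{m}_p$. Consequently
\[
a(E,B_i)=a(E,B_{i+1})+c_i\ord_EF_i\geq\bigl(b_p(B_{i+1})+c_i\bigr)\ord_E\mathfrak{m}_p.
\]
Together with Lemma \ref{deficit}, this gives
\begin{equation}
b_p(B_{i+1})+c_i\leq b_p(B_i)\leq d_i. \label{budget}
\end{equation}

\textit{Step 2: the range $d_i>m$.} Here we take $F_i$ from Lemma \ref{projection}, with $\deg F_i\leq e^{\ell/d_i}+1/N$. Let $j$ be the first index with $d_j\leq m$, and fix $p\in A_j$. For $i<j$, consider the interval
\[
I_i=\bigl(\,b_p(B_{i+1}),\ b_p(B_{i+1})+c_i\,\bigr].
\]
By (\ref{budget}), these intervals are disjoint and $I_i\subseteq(0,d_i]\subseteq(0,N]$. In particular $\sum_{i<j}c_i\leq N$. For $s\in I_i$ we have $d_i\geq\max(s,m+1)$. Therefore
\[
\deg B_j-N\leq1+\int_0^N\left(e^{\ell/\max(s,\,m+1)}-1\right)ds.
\]
The range $s\leq\ell$ contributes at most $\ell(e^{\ell/(m+1)}-1)$. For $s\geq\ell$ the integrand is at most $2\ell/s$, and this range contributes at most $2\ell\log N\leq2\ell^2$. Since $\ell>1$, we obtain
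\[
\deg B_j\leq N+t_j,\qquad\text{where }t_j=\ell\,e^{\ell/(m+1)}+2\ell^2.
\]

\textit{Step 3: the range $1\leq d_i\leq m$.} There are at most $m$ such indices, since $d_i$ is strictly decreasing. Put $L=2(m+1)\rho(G)$, and define $t_{i+1}=2t_i+L$ for $i\geq j$. Then
\begin{equation}
t_i+L=2^{i-j}(t_j+L)\leq K\qquad\text{for }j\leq i\leq j+m. \label{growth}
\end{equation}
We show by induction that $\deg B_i\leq N+t_i$.

Let $p\in A_i$ with $\dim Z_p(B_i)=d_i$. Proposition \ref{nonvanishing} gives an invariant $f_p$ of degree at most $t_i+L$ that vanishes at $p$ but not identically on $Z_p(B_i)$. By (\ref{growth}) and our assumption on $x$ and $y$, it vanishes at both $x$ and $y$. A general linear combination of the (at most two) polynomials $f_p$ vanishes identically on none of these centres. We let $F_i$ be its divisor.

As $F_i$ is an integral divisor through $x$ and $y$, we have $c_i\leq1$. Hence
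\[
\deg B_{i+1}\leq N+t_i+(t_i+L)=N+t_{i+1},
\]
which completes the induction.

\textit{Step 4: conclusion.} The construction stops at an index $n\leq j+m$ with $d_n=0$. By (\ref{growth}), the integer $k=\lceil t_n\rceil$ satisfies $\deg B_n-N\leq k\leq K$. Choose $p\in A_n$ and apply Lemma \ref{lift} to $B_n$ at $p$. Here $Z=\{p\}$ and $W=Gp$. By properties 1 and 2 of that lemma, every function on $Gp$ is the restriction of a polynomial in $H^0(\JJ(k))$. Taking $x=y$ proves the second assertion of the theorem.

Suppose now that $Gx\neq Gy$, and let $p'$ be the other point of $\{x,y\}$. Either $B_n$ is not lc at $p'$, or $p'\in A_n$ and $\{p'\}$ is an lc centre. By property 3 and $G$-stability, every section of $\JJ(k)$ vanishes on $Gp'$. Take a section equal to $1$ on $Gp$, and average it over $G$. The result is an invariant of degree at most $K$ that equals $1$ at $p$ and $0$ at $p'$. This contradicts the assumption on $x$ and $y$, and proves the first assertion.
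\end{proof}

\section{Some explicit examples}\label{examples}

\subsection{Arbitrary finite groups}

We write $M$, $\nu$ and $\rho$ for $M(G)$, $\nu(G)$ and $\rho(G)$, and we keep the notation $\ell=\log(2|G|)$.

\begin{corollary}\label{general}
For every finite group,
\begin{equation}
M\;\leq\;\bsep(G)\;\leq\;9\,\ell^2\,\nu\,M\,\min\left\{(2e)^{\sqrt\ell},\ 2^{\ell/\log M}\right\}. \label{explicit}
\end{equation}
In particular, (\ref{intro}) holds as $|G|\to\infty$.
\end{corollary}

\begin{proof}
The lower bound is Proposition \ref{lower}. For the upper bound, take $m=\lfloor\sqrt\ell\rfloor$ or $m=\lfloor\ell/\log M\rfloor$ in (\ref{K}). In both cases $m+1\leq3\ell$. In the first case $e^{\ell/(m+1)}\leq e^{\sqrt\ell}$, so that $K\leq9\ell^2\rho\,(2e)^{\sqrt\ell}$. In the second case $e^{\ell/(m+1)}\leq M\leq\rho$, so that $K\leq9\ell^2\rho\,2^{\ell/\log M}$. Now use (\ref{rho}).

Finally, $\nu$ is at most the number of divisors of $|G|$, which is $|G|^{O(1/\log\log|G|)}$ by \cite[Theorem 317]{HW}. This gives (\ref{intro}).
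\end{proof}

\subsection{Symmetric groups and simple groups}

In the next statement, the rank of a group of Lie type is that of the corresponding algebraic group.

\begin{corollary}\label{simple}
\begin{enumerate}
\item Let $G$ be the symmetric or alternating group of degree $n$. As $n\to\infty$,
\[
(1+o(1))\sqrt{n\log n}\;\leq\;\log\bsep(G)\;\leq\;(1+\log2+o(1))\sqrt{n\log n}.
\]
\item For simple groups of Lie type of bounded rank, $\bsep(G)=M^{1+o(1)}$ as $|G|\to\infty$.
\item For simple classical groups of rank $r$ over $\mathbb{F}_q$,
\[
\bsep(G)\leq M^{1+\log4/\log q+o(1)}
\]
as $r\to\infty$, uniformly in $q$.
\end{enumerate}
Consequently, $\bsep(G)\leq M^{3+o(1)}$ for all finite simple groups as $|G|\to\infty$. Moreover, $\bsep(G)\leq M^2$ for all but finitely many simple groups other than the classical groups with $q\leq4$.
\end{corollary}

\begin{proof}
In each case we use the second bound in (\ref{explicit}). Recall that the number of partitions of $n$ is at most $e^{3\sqrt n}$.

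1. Landau's theorem \cite{Landau} gives $\log M\sim\sqrt{n\log n}$ for $\mathfrak{S}_n$. The same holds for the alternating group, which contains a copy of $\mathfrak{S}_{n-2}$. We also have $\ell\sim n\log n$ and $\nu\leq e^{3\sqrt n}$. The claim follows.

2. Such a group has a cyclic subgroup, inside a maximal torus, of order at least $|G|^c$, where $c>0$ depends only on the bound for the rank. Thus $\ell/\log M$ is bounded, and $\ell^2\nu=|G|^{o(1)}=M^{o(1)}$.

3. We have $\ell\leq(2+o(1))r^2\log q$. The group contains a central quotient of $SL_a(Q)$, where $(a,Q)=(\lfloor(r+1)/2\rfloor,q^2)$ in the unitary case and $(a,Q)=(r-1,q)$ otherwise. A Singer cycle of $SL_a(Q)$ has order at least $Q^{a-1}/a$ modulo the centre. Hence $M\geq q^{r-2}/r$, and
\[
2^{\ell/\log M}\leq2^{(2+o(1))r}\leq M^{\log4/\log q+o(1)}.
\]
It remains to show that $\ell^2\nu=M^{o(1)}$. The group is a section of $GL_n(Q)$ for some $n\leq2r+1$ and $Q\in\{q,q^2\}$. Let $p$ be the characteristic. The order of any element divides $p^n\prod_i(Q^{a_i}-1)$ for some partition $(a_i)$ of $n$, and this product over $i$ is less than $Q^n$. By the divisor bound,
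\[
\nu\leq e^{3\sqrt n}(n+1)\,Q^{o(n)}=q^{o(r)}.
\]
Also $\ell^2=q^{o(r)}$, and the claim follows.

For the last assertions we use the classification of finite simple groups. Any infinite sequence of distinct nonabelian simple groups has a subsequence covered by one of the three cases. We have $1+\log2<2$ and $\log4/\log q\leq2$, and $\log4/\log q\leq\log4/\log5<1$ for $q\geq5$. For groups of prime order, $\bsep(G)=M$ by Noether's bound and Proposition \ref{lower}.
\end{proof}

\noindent\textbf{Remark.} Theorem \ref{thm} and Corollary \ref{general} do not depend on the classification. For abelian groups the bounds in \cite{Domokos} are sharper than (\ref{explicit}).

\section{Further issues and applications}\label{further}

\subsection{Symmetric powers and orbit recovery}

Koll\'ar and Tiep \cite{KT} proved, over any field, that every irreducible representation of $G$ occurs in $\mathrm{Sym}^kV$ for some $1\leq k\leq|G|$ when $V$ is faithful. Over $\mathbb{C}$, the second part of Theorem \ref{thm} gives the following.

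\begin{corollary}
If $V$ is faithful and $K$ is as in (\ref{K}), then $\bigoplus_{0\leq k\leq K}\mathrm{Sym}^kV$ contains the regular representation. In particular, one may take $K=M(G)\,|G|^{o(1)}$.
\end{corollary}

\begin{proof}
Choose a vector of $V^*$ with trivial stabilizer. The polynomials on $V^*$ of degree at most $K$ map onto the functions on its orbit, and these form the regular representation. Complete reducibility concludes the proof.
\end{proof}

Theorem \ref{thm} applies to real signals by complexification. Suppose that one observes independent copies of $gv+\sigma\xi$, where $g$ is uniform on $G$ and $\xi$ is standard Gaussian. By \cite{BBKNPW}, if the invariants of degree at most $K$ separate orbits, then $O(\sigma^{2K})$ observations suffice to recover the orbit of $v$ to any fixed accuracy, as $\sigma\to\infty$. Thus (\ref{explicit}) bounds this exponent for every signal, with no genericity assumption.

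\subsection{Generating invariants}

The factor $2^m$ in (\ref{K}) arises because each application of Proposition \ref{nonvanishing} may double the cost of the divisor. Replacing this factor by $e^{o(m)}$ would give $\bsep(G)=M(G)^{1+o(1)}$ for all simple groups. It would also be of interest to know whether (\ref{intro}) holds for the Noether number $\beta(G)$. Our argument concerns reduced orbits, whereas generation depends on the nonreduced fibre of the quotient map over the origin, and we leave this question open.

\end{document}
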